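\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FB}{\mathrm{FB}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\ind}{\mathbf{1}}

\title{Balancing Costs Among Stakeholders in Bayesian Mechanisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how well a mechanism can limit the cost of the worst-off of $n$ agents, or any other monotone norm of their costs. Types are independent, the prior is known, and only Bayesian incentive compatibility is required. Replacing the norm by a linear combination of the costs and running weighted VCG loses at most a factor $\rho$, which depends only on the norm. We prove that for every $n$ and every such norm there is an instance on which every Bayesian incentive compatible mechanism, randomized or not, loses at least $\rho/50$.

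The worst-case gap between the first best and the second best is therefore $\Theta(n)$ for the maximum cost and $\Theta(n^{1-1/p})$ for the $\ell_p$ norm. The proof folds the incentive constraints into the objective as virtual costs, and bounds the result profile by profile on a randomly constructed instance.

The tight bound of $\Theta(n)$ carries over to min-max paths, to makespan on unrelated machines with incompatible jobs, and to makespan with supermodular costs. For submodular costs we prove a lower bound of $\Omega(\sqrt n)$.
\end{abstract}

\noindent\textbf{Keywords:} Bayesian mechanism design; min-max objectives; makespan; virtual costs; trade-offs

\section{Introduction}

A designer who imposes costs on several parties usually cares about how the costs are spread, and not only about their sum. The VCG mechanism minimizes the sum, or any fixed weighted sum, while making truthful reporting a dominant strategy. It is indifferent, however, between an outcome that costs each of $n$ agents one unit and an outcome that costs a single agent $n$ units.

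The standard example is scheduling, where the objective is the load of the busiest machine. \citet{NR01} observed that VCG is an $n$-approximation and conjectured that no deterministic truthful mechanism is better. The conjecture is now a theorem \citep{CKK23}, and randomization saves at most a factor of about two \citep{ACKKS26,Li26,WXZ26}.

These impossibility results concern dominant strategies. A designer who knows the distribution of the agents' types can ask for less, namely that truthful reporting be a Bayesian equilibrium. Incentive constraints then need to hold only on average over the types of the others. For welfare maximization, this relaxation is known to remove the conflict between incentives and efficient approximation \citep{HKM11,BH11}. One might hope that it also removes the conflict between incentives and a balanced division of costs.

\citet{CHMS13} formulate the relevant question for non-linear objectives such as makespan: how large can the gap be between the expected optimum without incentive constraints (the \emph{first best}) and with them (the \emph{second best})? For min-max objectives VCG gives an upper bound of $n$. To our knowledge, no lower bound that grows with $n$ has been published for Bayesian mechanisms, even for unrestricted costs. This paper determines the gap for unrestricted costs, up to a universal constant, for every monotone norm.

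\subsection{Our Contribution}

Our starting point is the approach of \citet{BCKKK14} to trade-offs in ad auctions. They merge the objectives of the stakeholders into a single linear combination, absorb constraints into it through Lagrange multipliers, and optimize it separately at each profile of types. We use this idea on both sides of our bound.

We first use it to design a mechanism. Every monotone norm has a best linear approximation on the non-negative orthant, with some distortion $\rho$, and weighted VCG minimizes this linear function. This gives a $\rho$-approximation by a standard argument.

Next we use it to prove our main result, Theorem~\ref{thm:main}: for every monotone norm, there is an instance with independent types on which the second best is at least $\rho/50$ times the first best. So randomization, knowledge of the prior and the weaker incentive constraints together improve on the linear objective by at most a constant factor in the worst case. The bound allows arbitrary payments and makes no computational assumption.

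The difficulty lies in independence. A lower bound for dominant strategies may choose each agent's deviations to suit the types of the others. Here the deviations must be fixed in advance, and the instance must be hard on average over a product distribution. We achieve this by scattering copies of one gadget at random over the space of profiles. The copies are dense enough that a typical profile has a balanced outcome. They are also sparse enough that a mechanism cannot restore incentives without overloading someone.

Finally, we turn to specific problems. The gap is $\Theta(n)$ for min-max paths, for unrelated machines when some pairs of jobs may not share a machine, and for machines with supermodular costs. It is $\Omega(\sqrt n)$ for batch machines, whose costs are submodular; we do not know whether this last bound is tight. Our constructions do not apply to additive machines without side constraints, and we make no claim about that case.

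\subsection{Related Work}

\citet{Rob79} showed that on an unrestricted domain, every deterministic dominant-strategy mechanism with at least three outcomes in its range maximizes an affine function of the agents' values. Our main theorem can be read as a quantitative counterpart for randomized Bayesian mechanisms. It concerns their worst-case performance and does not characterize them. Bayesian and dominant-strategy implementation are equivalent for independent one-dimensional types with linear utilities, but the equivalence fails in higher dimensions \citep{GGKMS13}. Lower bounds for dominant strategies therefore do not transfer to our setting.

For makespan with dominant strategies, \citet{CKK20} proved a deterministic lower bound of $\Omega(\sqrt n)$ for submodular costs, and later the tight bound of $n$ for additive costs \citep{CKK23}. \citet{LMP18} proved the deterministic bound of $n$ for min-max paths. \citet{ACKKS26}, \citet{Li26} and \citet{WXZ26} proved a lower bound of $(n+1)/2$ for scheduling mechanisms that are truthful in expectation.

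The closest earlier result is due to \citet{MS18}, who gave a lower bound of $1.2$ for deterministic Bayesian incentive compatible scheduling on two machines; see also the recent study of Bayesian scheduling by \citet{Mua26}. \citet{CHMS13} and \citet{GK17} obtained upper bounds when processing times are independent and machines are a priori identical. \citet{DW15} gave a polynomial-time $2$-approximation to the second best. \citet{CIL12} ruled out approximation-preserving black-box reductions for makespan, even in the Bayesian setting. Their result limits what a reduction can compute, whereas ours limits which mechanisms exist.

Several of our tools are borrowed. Virtual values originate with \citet{Mye81}. Summing incentive constraints around a cycle is due to \citet{Roc87}, and \citet{LS09} applied it to scheduling. Objectives perturbed by virtual costs are central to \citet{DW15}, and \citet{CDW16} derive virtual values from Lagrange multipliers that form a flow. Covering space by random translates goes back to \citet{Rog57}. Bounding a minimum through the expectation of a partition function is standard for the random energy model of \citet{Der81}. What is new here is the hard instance and its analysis.

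\section{Preliminaries}

There are $n$ agents, and the designer must choose one outcome from a finite set $O$. An \emph{instance} and a mechanism for it are described as follows.
\begin{itemize}
\item $t_i\in T_i$: the private type of agent $i$. Each $T_i$ is finite, and types are drawn independently from known distributions. We write $t=(t_1,\dots,t_n)$.
\item $c_i(t_i,o)\ge 0$: the cost of outcome $o$ to agent $i$. The vector of costs is $c(t,o)$.
\item $x(t)$: the outcome chosen when $t$ is reported. It may be random.
\item $p_i(t)\in\R$: the expected payment to agent $i$, whose utility is payment minus cost.
\end{itemize}
A mechanism is \emph{Bayesian incentive compatible} (BIC) if, for all $i$ and all $t_i,t_i'\in T_i$,
\[
\E\big[p_i(t_i,t_{-i})-c_i(t_i,x(t_i,t_{-i}))\big]\ \ge\ \E\big[p_i(t_i',t_{-i})-c_i(t_i,x(t_i',t_{-i}))\big].
\]
The expectations are over $t_{-i}$ and the randomness of $x$. We impose neither individual rationality nor budget balance, and we let a mechanism distinguish types that have identical costs. These choices only strengthen the lower bounds.

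For the designer's objective we use:
\begin{itemize}
\item $\|\cdot\|$: a norm on $\R^n$ that is \emph{monotone}, meaning that $0\le c\le c'$ implies $\|c\|\le\|c'\|$.
\item $\FB=\E[\min_o\|c(t,o)\|]$: the first best.
\item $\SB$: the second best, which is the infimum of $\E\|c(t,x(t))\|$ over BIC mechanisms.
\item $w_i>0$: the norm of the $i$th unit vector.
\item $\rho=\max\{\sum_i w_ic_i/\|c\| : c\ge0,\ c\ne0\}$: the \emph{distortion} of the norm, which lies in $[1,n]$.
\end{itemize}
The \emph{gap} of a class of instances is the supremum of $\SB/\FB$ over its members with $\FB>0$.

\section{Linear Optimization}
\label{sec:linear}

The simplest way to handle a norm is to replace it by a linear combination of the costs. The following theorem is the argument of \citet{NR01} for makespan, written for a general norm.

\begin{theorem}
\label{thm:linear}
The rule that minimizes $\sum_i w_ic_i(t_i,o)$ can be implemented in dominant strategies, and it is a $\rho$-approximation at every profile. In particular, $\SB\le\rho\,\FB$.
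\end{theorem}
\begin{proof}
Pay agent $i$ the amount $-\frac1{w_i}\sum_{k\ne i}w_kc_k(t_k,x(t))$. Its utility is then a negative multiple of the weighted sum evaluated at its true type, and a truthful report minimizes that sum. For any outcome $o$, the triangle inequality and the definition of $\rho$ give
\[
\|c(t,x(t))\|\le\sum_i w_ic_i(t_i,x(t))\le\sum_i w_ic_i(t_i,o)\le\rho\,\|c(t,o)\|.\qedhere
\]
\end{proof}

No linear function has smaller distortion. If $\|c\|\le v\cdot c\le r\|c\|$ for all $c\ge0$, then the unit vectors show that $v\ge w$, and hence $r\ge\rho$.

\subsection{Implications for Symmetric Norms}

If the norm is invariant under permutations of the agents, then averaging a vector over all permutations preserves its sum and does not increase its norm. Thus $\rho=nw_1/\|(1,\dots,1)\|$. This equals $n$ for the maximum, $n^{1-1/p}$ for the $\ell_p$ norm, and $n/k$ for the sum of the $k$ largest costs.

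\section{Incentive-Constrained Optimization}
\label{sec:constrained}

The mechanism of Section~\ref{sec:linear} ignores the prior. We now let the designer optimize the norm itself, subject only to the BIC constraints, and show that little is gained in the worst case.

\begin{theorem}
\label{thm:main}
For every $n$ and every monotone norm on $\R^n$, there is an instance with $\FB>0$ and
\[
\SB\ \ge\ \frac{\rho}{50}\,\FB .
\]
\end{theorem}

\begin{corollary}
The gap of the class of all instances lies between $\rho/50$ and $\rho$. It is $\Theta(n)$ for the maximum, $\Theta(n^{1-1/p})$ for the $\ell_p$ norm, and $\Theta(n/k)$ for the sum of the $k$ largest costs.
\end{corollary}

The proof has two parts. The first replaces the constrained problem by an unconstrained one that can be solved at each profile. The second constructs an instance on which the unconstrained problem has a large value.

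\begin{definition}
An instance is \emph{cyclic} if each $t_i$ is uniform on $T_i$ and each $T_i$ comes with a cyclic permutation $\sigma_i$. The \emph{virtual cost} of agent $i$, and the \emph{Lagrangian} with multiplier $\lambda\ge0$, are
\[
\phi_i(t_i,o)=c_i(t_i,o)-c_i(\sigma_i(t_i),o),\qquad
L(t,o)=\max_i c_i(t_i,o)+\lambda\sum_i\phi_i(t_i,o).
\]
\end{definition}

\begin{lemma}
\label{lem:dual}
In a cyclic instance, every BIC mechanism satisfies
\[
\E\big[\max_i c_i(t_i,x(t))\big]\ \ge\ \E\big[\min_o L(t,o)\big].
\]
\end{lemma}
\begin{proof}
Fix $i$. Let $P(r)$ be its expected payment when it reports $r$, which by independence does not depend on its true type. Let $C(r',r)$ be its expected cost when its type is $r'$ and it reports $r$. Type $\sigma_i(r)$ does not gain by reporting $r$, so
\[
P(\sigma_i(r))-C(\sigma_i(r),\sigma_i(r))\ \ge\ P(r)-C(\sigma_i(r),r).
\]
When we sum over $r\in T_i$ the payments cancel, leaving $\sum_r C(r,r)\le\sum_r C(\sigma_i(r),r)$. This says that $\E[\phi_i(t_i,x(t))]\le0$. The expected maximum cost is therefore at least $\E[L(t,x(t))]$, which is at least $\E[\min_o L(t,o)]$.
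\end{proof}

\begin{proposition}
\label{prop:hard}
Suppose that $w_i=1$ for all $i$ and that $\rho>1$. There is a cyclic instance with $\FB>0$ in which, for $\lambda=50/e$,
\[
\E\big[\min_o L(t,o)\big]\ >\ \frac{\rho}{50}\,\FB .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\rho=1$, any instance with $\FB>0$ will do. Otherwise consider the norm $\|c\|'=\|(c_1/w_1,\dots,c_n/w_n)\|$. It has unit weights and distortion $\rho$, and monotonicity gives $\|c\|'\ge\max_ic_i$ for $c\ge0$. Lemma~\ref{lem:dual} and Proposition~\ref{prop:hard} prove the theorem for $\|\cdot\|'$. Now divide the costs of each agent $i$ by $w_i$. Dividing its payments by $w_i$ as well gives a bijection between the BIC mechanisms of the two instances, so the theorem holds for $\|\cdot\|$.
\end{proof}

\subsection{The Hard Instance}

We now construct the instance for Proposition~\ref{prop:hard}. Choose $a\ge0$ with $\sum_ia_i=1$ and $\|a\|=1/\rho$. An agent with $a_i=0$ is given a single type and zero costs, and plays no further role. We may thus assume that every $a_i$ is positive. Since $\rho>1$, we still have $n\ge2$.

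We fix the constants
\[
\delta=\frac1{100},\qquad \kappa=\frac{1-e^{-\delta}}{\delta},\qquad A=2e^{1+(e-1)\delta},\qquad s=\frac{\kappa}{A},\qquad \tau=\frac{s}{2e}=0.033091\ldots
\]
Note that $\lambda\delta=1/(2e)$. Let $N$ be an integer so large that
\[
N>\frac{n+\ln\rho}{\min_ia_i}\qquad\text{and}\qquad H:=s(N-1)\ge1+n\tau .
\]
Finally, let $\mu=n!\,n^{-n}\prod_ia_i$. The formula for the volume of a simplex gives
\begin{equation}
\label{eq:volume}
\mu\cdot\mathrm{vol}\{y\in\R^n: y\ge0,\ a\cdot y\le n+r\}=\max\{0,\,1+r/n\}^n\le e^r\qquad\text{for all }r\in\R.
\end{equation}

Let $\mathbb{T}$ be the circle $\R/2N\mathbb{Z}$. The instance is as follows.
\begin{itemize}
\item Types:
\begin{itemize}
\item $T_i$ consists of the $200N$ multiples of $\delta$ in $\mathbb{T}$, and $\sigma_i(t_i)=t_i+\delta$.
\end{itemize}
\item Anchors:
\begin{itemize}
\item A finite set of \emph{anchors} is drawn from a Poisson process of intensity $\mu$ on $\mathbb{T}^n$. We will later fix one realization, which is known to everyone.
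\item The \emph{offset} of anchor $z$ at profile $t$ is the vector $y\in[-N,N)^n$ with $y_i\equiv z_i-t_i$ modulo $2N$. The coordinate $y_i$ depends on the profile only through $t_i$.
\end{itemize}
\item Outcomes:
\begin{itemize}
\item A \emph{default} outcome costs $1$ to agent $1$ and $0$ to the others, whatever their types.
\item For each anchor $z$ and each $b\in\R^n$ with $a\cdot b=n$, there is an outcome $(z,b)$ with
\[
c_i(t_i,(z,b))=\min\big\{H,\ a_ie^{y_i-b_i}+s\max\{0,-y_i\}\big\},
\]
where $y$ is the offset of $z$. We will keep only finitely many of these outcomes.
\end{itemize}
\end{itemize}
For each fixed $t$, the offsets form a Poisson process of intensity $\mu$ on $[-N,N)^n$.

The two terms of the cost have opposite roles. The exponential term can be spread among the agents in proportion to $a$ by a suitable choice of $b$. But it shrinks as a type advances, so its virtual cost is positive, and a BIC mechanism must offset it. The only source of negative virtual cost is the linear term, which grows once an agent has passed the anchor. That term cannot be spread, because $b$ does not affect it.

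\subsection{Bounding the First and Second Best}

For $y\in\R^n$, define
\[
u(y)=a\cdot y-n,\qquad \omega(y)=\max_i\max\{0,-y_i\},\qquad q(y)=|\{i:y_i<\delta\}|.
\]
Let $X(t)$ be the least value of $u(y)$ over the offsets $y\ge0$ at $t$, or $+\infty$ if there are none. Put $U(t)=\min\{e^{X(t)},\rho\}$.

\begin{lemma}
\label{lem:first}
At every profile $t$, some outcome $o_t$ satisfies $\|c(t,o_t)\|\le U(t)/\rho$. For each fixed $t$, the expectation of $U(t)$ over the anchors is less than $1.653$.
\end{lemma}
\begin{proof}
If $U(t)=\rho$, take the default outcome. Otherwise take an anchor $z$ whose offset $y\ge0$ attains $X(t)$, and set $b_i=y_i-X(t)$. Then $a\cdot b=n$, and the cost vector of $(z,b)$ is at most $e^{X(t)}a$, which has norm $U(t)/\rho$.

For $0\le r\le\ln\rho$, the simplex in \eqref{eq:volume} lies inside $[0,N)^n$ by the choice of $N$. The event $X(t)>r$ says that it contains no offset. Since $n\ge2$,
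\[
\Pr[X(t)>r]=\exp\big(-(1+r/n)^n\big)\le\exp(-1-r-r^2/4).
\]
Therefore
\[
\E[U(t)]\le1+\int_0^{\ln\rho}e^r\Pr[X(t)>r]\,dr\le1+\frac1e\int_0^\infty e^{-r^2/4}\,dr=1+\frac{\sqrt\pi}{e}<1.653 .\qedhere
\]
\end{proof}

To bound the Lagrangian over all outcomes at once, define
\[
h(y)=2e\,\omega(y)+Ae^{u(y)}-q(y),\qquad Z(t)=e^{-1/\tau}+\sum_{y}e^{-h(y)},
\]
where the sum is over the offsets of all anchors at $t$.

\begin{lemma}
\label{lem:pointwise}
For every set of anchors, every profile $t$ and every outcome $o$, we have $L(t,o)\ge-\tau\ln Z(t)$.
\end{lemma}
\begin{proof}
Since $Z(t)\ge e^{-1/\tau}$, the claim holds whenever $L(t,o)\ge1$. This covers the default outcome, for which $L=1$.

Let $o=(z,b)$, let $y$ be the offset of $z$, and consider an agent $i$. If its cost is $H$, then $\phi_i\ge0$, because no cost exceeds $H$. If its cost is less than $H$, then $y_i>-(N-1)$, so its offset at type $t_i+\delta$ is $y_i-\delta$. In passing to that type, the exponential term falls by $\kappa\delta a_ie^{y_i-b_i}$. The linear term rises by at most $s\delta$, and it does not rise unless $y_i<\delta$. Capping the new cost at $H$ can only increase $\phi_i$. Hence
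\begin{equation}
\label{eq:virtual}
\lambda\phi_i\ \ge\ \frac1{2e}\Big(\kappa a_ie^{y_i-b_i}-s\,\ind[y_i<\delta]\Big)=\tau\Big(Aa_ie^{y_i-b_i}-\ind[y_i<\delta]\Big).
\end{equation}
In both cases $\lambda\phi_i\ge-\tau$. So if some agent has cost $H$, then $L(t,o)\ge H-n\tau\ge1$.

Otherwise \eqref{eq:virtual} holds for every agent, and the maximum cost is at least $s\,\omega(y)=2e\tau\,\omega(y)$. By convexity,
\[
\sum_ia_ie^{y_i-b_i}\ge e^{a\cdot y-a\cdot b}=e^{u(y)}.
\]
Adding these bounds gives $L(t,o)\ge\tau h(y)\ge-\tau\ln Z(t)$.
\end{proof}

The last ingredient is an estimate that does not depend on $n$ or $a$. Its proof is in Appendix~\ref{app:integral}.

\begin{lemma}
\label{lem:integral}
$\displaystyle \mu\int_{\R^n}e^{-h(y)}\,dy\le\frac1e$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Fix $t$ and take expectations over the anchors. Since $1/\tau>30$, Lemma~\ref{lem:integral} gives $\E[Z(t)]\le e^{-30}+e^{-1}$. By Jensen's inequality and Lemma~\ref{lem:first},
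\[
\E[-\tau\ln Z(t)]\ \ge\ \tau(1-e^{-29})\ >\ 0.03309\ >\ \frac{1.653}{50}\ >\ \frac{\E[U(t)]}{50}.
\]
This holds for each of the finitely many profiles. Some realization of the anchors therefore satisfies $\E_t[-\tau\ln Z(t)]>\E_t[U(t)]/50$, where $\E_t$ averages over profiles.

Fix this realization, and let $O$ consist of the outcomes $o_t$ of Lemma~\ref{lem:first}, one for each profile. Every outcome has positive cost to agent $1$, so $\FB>0$. Lemmas~\ref{lem:pointwise} and~\ref{lem:first} now give
\[
\E_t\big[\min_{o\in O}L(t,o)\big]\ \ge\ \E_t[-\tau\ln Z(t)]\ >\ \frac{\E_t[U(t)]}{50}\ \ge\ \frac{\rho}{50}\,\FB .\qedhere
\]
\end{proof}

The bound survives small violations of the incentive constraints. If every type may gain up to $\epsilon$ by misreporting, the proof of Lemma~\ref{lem:dual} gives $\E[\phi_i]\le\epsilon$, so its conclusion weakens by $\lambda n\epsilon$. For the maximum cost and $\epsilon=\FB/2000$, the ratio is still at least $n/100$.

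\section{Paths and Schedules with Conflicts and Batches}
\label{sec:applications}

So far the outcomes have been abstract. We now consider problems in which they have combinatorial structure. Throughout this section the objective is the maximum cost, so Theorem~\ref{thm:linear} bounds every gap by $n$.

In the \emph{min-max path} problem of \citet{LMP18}, the edges of a graph are divided among the agents, who privately know the costs of their own edges. The designer selects a simple path between two given vertices. Each agent bears the total cost of its selected edges.

\begin{theorem}
For $n\ge2$, the gap of the min-max path problem lies between $n/50$ and $n$.
\end{theorem}
\begin{proof}
Take the instance of Theorem~\ref{thm:main}. Join the two vertices by internally disjoint paths of $n$ edges, one path for each outcome $o$. The $i$th edge of this path belongs to agent $i$ and costs $c_i(t_i,o)$. Paths correspond exactly to outcomes, with the same costs.
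\end{proof}

\subsection{Extensions of Unrelated Machines}

In scheduling, the agents are machines and an outcome assigns each job to one machine. The cost of a machine is its load, and the maximum cost is the makespan. On \emph{unrelated} machines, the load is the sum of the machine's processing times for its jobs. We consider two ways in which jobs may interfere with each other.

\begin{definition}
In scheduling with \emph{incompatible jobs}, the machines are unrelated, and a public graph lists the pairs of jobs that may not share a machine. In scheduling with \emph{supermodular costs}, every assignment is allowed, and each load is a monotone supermodular function of the machine's set of jobs.
\end{definition}

\begin{theorem}
For $n\ge4$, the gap of each of these two problems lies between $n/50$ and $n$.
\end{theorem}
\begin{proof}
Take the instance of Proposition~\ref{prop:hard}. By duplicating outcomes we may assume that $|O|$ is odd and at least $3$. Machine indices are taken modulo $n$. Each job has a few \emph{eligible} machines, and takes a large fixed time $W$ on all others.
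\begin{itemize}
\item Jobs:
\begin{itemize}
\item $J_{o,i}$, for each outcome $o$ and machine $i$, takes time $c_i(t_i,o)$ on machine $i$ and time $0$ on machine $i+1$.
\item $G_o$, for each outcome $o$, takes time $0$ on machines $1$, $2$ and $3$.
\item $F_{o,o'}$, for each ordered pair of distinct outcomes, takes time $0$ on machines $1$ and $3$.
\end{itemize}
\item Conflicts:
\begin{itemize}
\item $J_{o,i}$ conflicts with $J_{o,i+1}$.
\item The jobs $G_o$ form one cycle of conflicts, and $G_o$ also conflicts with $J_{o,1}$.
\item $F_{o,o'}$ conflicts with $J_{o,1}$ and with $J_{o',3}$.
\end{itemize}
\end{itemize}

Call a schedule \emph{proper} if it uses only eligible machines and respects all conflicts. In a proper schedule, if $J_{o,i}$ is on machine $i$, then $J_{o,i-1}$ must be on machine $i-1$. So for each $o$, either every $J_{o,i}$ is on machine $i$, in which case we call $o$ \emph{active}, or every $J_{o,i}$ is on machine $i+1$.

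An odd cycle cannot be colored with two colors, so some $G_o$ is on machine $2$, and that $o$ is active. If two outcomes $o$ and $o'$ were active, then $F_{o,o'}$ could not be placed. Thus exactly one outcome $o$ is active, and the loads are $c_i(t_i,o)$ for all types.

Conversely, each $o$ is the active outcome of some proper schedule. Put $G_o$ on machine $2$, and alternate the rest of the cycle between machines $1$ and $3$. Put $F_{o',o''}$ on machine $3$ if $o'=o$, and on machine $1$ otherwise.

Every feasible schedule that is not proper has makespan at least $W$, while its virtual costs do not depend on $W$. For large $W$, such a schedule minimizes neither the makespan nor the Lagrangian at any profile. So $\FB$ and $\E[\min_oL(t,o)]$ are unchanged, and Lemma~\ref{lem:dual} proves the bound for incompatible jobs.

For supermodular costs, allow every assignment, and add $W$ to the load of a machine for each conflicting pair that it holds. The load is an additive function plus a non-negative multiple of the number of conflict edges inside the set, so it is monotone and supermodular. The same argument applies.
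\end{proof}

\subsection{A Lower Bound for Submodular Costs}

Jobs may also be cheaper together than apart. A \emph{batch machine} runs all of its jobs in parallel, so its load is the largest of their processing times, or $0$ if it has none. This cost function is monotone and submodular. Without incentives the problem is easy, since it is optimal to give each job to its fastest machine. Nevertheless, incentives cost a polynomial factor.

\begin{theorem}
\label{thm:batch}
For $n\ge2$, the gap of makespan minimization on batch machines is at least $\sqrt n/140$.
\end{theorem}

The proof, in Appendix~\ref{app:batch}, again uses costs that decay exponentially along the cycle. It has no anchors, and instead relies on the concentration of the average type. This restricts the cycle to about $\sqrt n$ types and accounts for the weaker bound.

\section{Discussion}

We have determined, up to a factor of $50$, how much Bayesian incentive constraints can cost a designer who minimizes a monotone norm of the agents' costs. For every such norm, minimizing one fixed linear combination of the costs is within this factor of the best worst-case guarantee. For the maximum, the conclusion persists in path selection and in two extensions of unrelated machine scheduling. A sublinear guarantee must therefore rely on a restriction on the costs, the outcomes or the prior that goes beyond independence.

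Three questions are left unanswered. First, what is the right constant, and can Bayesian mechanisms guarantee a ratio of $(1-\epsilon)n$ for the maximum, for some fixed $\epsilon>0$? Second, where between $\sqrt n$ and $n$ does the gap for submodular costs lie? Finally, our constructions use exponentially many outcomes or jobs. Does a linear gap also arise in graphs or scheduling instances of polynomial size?

\appendix

\section{Proof of Lemma~\ref{lem:integral}}
\label{app:integral}

We first bound a weighted volume.

\begin{lemma}
\label{lem:stretch}
For $d\ge0$ and $v>0$, let $D(d,v)=\{y\in\R^n:\omega(y)\le d,\ e^{u(y)}\le v\}$. Then
\[
\mu\int_{D(d,v)}e^{q(y)}\,\mathrm{d}y\ \le\ v\,\exp\big(e\,d+(e-1)\delta\big).
\]
\end{lemma}
\begin{proof}
Let $g:[-d,\infty)\to[0,\infty)$ be the increasing piecewise linear bijection that has slope $e$ on $[-d,\delta)$ and slope $1$ afterwards. For every $\xi\ge-d$,
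\[
g(\xi)\le(\xi+d)+(e-1)(d+\delta)=\xi+e\,d+(e-1)\delta .
\]
The map $y\mapsto(g(y_1),\dots,g(y_n))$ is injective on $D(d,v)$, and its Jacobian is $e^{q(y)}$ almost everywhere. So the integral equals the volume of the image of $D(d,v)$. Since $\sum_ia_i=1$, this image lies in the simplex of \eqref{eq:volume} with $r=\ln v+e\,d+(e-1)\delta$. The claim follows from \eqref{eq:volume}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:integral}]
For every $y$,
\[
\exp\big(-2e\,\omega(y)-Ae^{u(y)}\big)=\int_0^\infty\!\!\int_0^\infty 2e\exp(-2e\,\xi)\cdot A\exp(-Av)\cdot\ind[y\in D(\xi,v)]\,\mathrm{d}v\,\mathrm{d}\xi .
\]
Multiply by $\mu e^{q(y)}$ and integrate over $y$. All terms are non-negative, so we may exchange the order of integration. Lemma~\ref{lem:stretch} then gives
\begin{align*}
\mu\int_{\R^n}e^{-h(y)}\,\mathrm{d}y
&\le e^{(e-1)\delta}\int_0^\infty 2e\exp(-e\,\xi)\,\mathrm{d}\xi\int_0^\infty Av\exp(-Av)\,\mathrm{d}v\\
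&=e^{(e-1)\delta}\cdot2\cdot\frac1A=\frac1e .\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem~\ref{thm:batch}}
\label{app:batch}

\begin{proof}
Let $\ell=\lceil\sqrt n\,\rceil$, $m=(\ell+1)/2$ and $M=\ell/64$. We use the multiplier $\lambda=\ell/(4n)$ and the following cyclic instance.
\begin{itemize}
\item Types:
\begin{itemize}
\item $T_i=\{1,\dots,\ell\}$, with $\sigma_i(t_i)=t_i-1$ for $t_i>1$ and $\sigma_i(1)=\ell$.
\end{itemize}
\item Jobs:
\begin{itemize}
\item There is one job for each $v\in\{-\ell-1,\dots,\ell+1\}^n$ with $\sum_iv_i\le0$.
\item Job $v$ takes time $\min\{M,\,2^{t_i-m+v_i}\}$ on machine $i$.
\end{itemize}
\end{itemize}
Write $\bar t=\frac1n\sum_it_i$ and $V=2^{\bar t-m}$, and let $Q$ be the number of machines of type $1$.

We first bound the first best. For each job $v$, some machine has $t_i+v_i\le\bar t$ and so processes it in time at most $V$. The optimal makespan is therefore at most $V$. Each $t_i-m$ has mean zero and ranges over an interval of length $\ell-1<\sqrt n$, so Hoeffding's lemma gives
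\[
0<\FB\le\E[V]\le\exp\Big(\frac{(\ln2)^2(\ell-1)^2}{8n}\Big)<1.07 .
\]

We next claim that if every load $c_i$ of a schedule is less than $M$, then $\sum_ic_i\ge nV/4$. Let $v_i$ be the least integer in $\{-\ell-1,\dots,\ell+1\}$ with $2^{t_i-m+v_i}>c_i$. It exists because $2^{t_i-m+\ell+1}\ge2^{(\ell+3)/2}>M$. If $v$ were a job, its time on every machine would exceed that machine's load, so it would be unassigned. Hence $\sum_iv_i>0$.

If $v_i>-\ell-1$, minimality gives $2^{t_i-m+v_i}\le2c_i$. Otherwise $2^{t_i-m+v_i}\le2^{-m-1}\le V/4$. By the inequality of arithmetic and geometric means,
\[
nV\ \le\ \sum_i2^{t_i-m+v_i}\ \le\ 2\sum_ic_i+\frac{nV}{4},
\]
which proves the claim.

Now consider the virtual costs of an arbitrary schedule. If $t_i>1$, no processing time increases in passing to $\sigma_i(t_i)$, so $\phi_i\ge0$. If in addition $c_i<M$, then the time of every job on machine $i$ is halved, so $\phi_i=c_i/2$. If $t_i=1$, then $\phi_i\ge c_i-M$.

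It follows that a schedule with makespan $M$ has $L\ge M-\lambda MQ$. By the claim, every other schedule has $L\ge\lambda nV/8-\lambda MQ=2MV-\lambda MQ$. Thus
\[
\min_oL(t,o)\ \ge\ M\big(\min\{1,2V\}-\lambda Q\big).
\]
The variance of $\bar t$ is $(\ell^2-1)/(12n)\le1/4$, so Chebyshev's inequality gives $\Pr[V\ge1/2]\ge3/4$. Also, $\E[\lambda Q]=\lambda n/\ell=1/4$. By Lemma~\ref{lem:dual},
\[
\SB\ \ge\ M\Big(\frac34-\frac14\Big)=\frac{\ell}{128}\ \ge\ \frac{\sqrt n}{140}\,\FB .\qedhere
\]
\end{proof}

\end{document}
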